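\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{claim}{Claim}

\begin{document}

\title[A converse of the rectangle condition]{A converse of the rectangle condition and estimates of Hempel distance from Heegaard diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rectangle condition of Casson--Gordon forces a Heegaard splitting to have Hempel distance at least two.
We prove a converse: in every genus, a splitting of distance greater than ten satisfies the rectangle condition.
The required disk systems are obtained by extending any Heegaard diagram that Whitehead moves cannot simplify.
We also show that the curves of such a diagram realize the Hempel distance up to an additive error independent of the genus.
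\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, orientable, connected $3$-manifold.
A {\it Heegaard splitting} $(\Sigma ,H,H^\ast )$ presents $M$ as the union of two handlebodies $H$ and $H^\ast $ along their common boundary $\Sigma $.
Throughout, the genus $g$ of $\Sigma $ is at least two, and a {\it curve} is an essential, simple, closed curve on $\Sigma $.
A {\it meridian} of a handlebody is a curve that bounds a disk in it.
The curve graph has the isotopy classes of curves as vertices, with edges given by disjointness, and we write $d$ for its metric.
The {\it Hempel distance} $d(\Sigma )$ is the least distance between a meridian of $H$ and a meridian of $H^\ast $ \cite{Hempel}.
The splitting is {\it strongly irreducible} if $d(\Sigma )\geq 2$.

By a {\it disk system} we mean a family of disjoint, non-isotopic meridians whose disks cut the handlebody into balls.
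It is {\it minimal} if it has $g$ curves, and {\it maximal} if it has $3g-3$.
A {\it diagram} $(\alpha ,\beta )$ consists of disk systems of $H$ and $H^\ast $ in minimal position, and it is a {\it Heegaard diagram} if both systems are minimal.
We call a Heegaard diagram {\it reduced} if no Whitehead move, on either side, lowers its number of crossings.
Every splitting has a reduced diagram, for instance one with fewest crossings.

\subsection{Necessity of the rectangle condition}

Casson--Gordon \cite{Casson-Gordon} showed that a splitting is strongly irreducible if some pair of maximal disk systems satisfies their rectangle condition; see \cite{Kobayashi} for a published account.
Koda--Takao \cite{Koda-Takao} extended the condition and this theorem to arbitrary disk systems, using $2$-connected graphs.

The condition concerns one diagram among infinitely many, so its failure for a given diagram says little about the splitting.
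Kwon--Kang--Lee \cite{Kwon-Kang-Lee} raised the problem of how close the rectangle condition is to strong irreducibility.
They found a strongly irreducible splitting of genus two for which all pairs of maximal disk systems fail it, and expressed the expectation that the two properties are nevertheless not far apart.
To our knowledge, it has not been known whether any lower bound on the distance, even one depending on the genus, implies the rectangle condition.

We show that one bound works for all genera, and that there is no need to search for the diagram.
\begin{theorem}\label{converse}
Let $(\Sigma ,H,H^\ast )$ be a Heegaard splitting with $d(\Sigma )>10$.
Then every reduced Heegaard diagram of it satisfies the rectangle condition.
Moreover, the two disk systems of the diagram extend to maximal disk systems satisfying the original condition of Casson--Gordon.
\end{theorem}
\noindent
The terms are defined in Section~\ref{definitions}, and the proof is in Subsection~\ref{proof_converse}.
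We do not determine the best constant.
Section~\ref{examples} shows that $10$ cannot be replaced by $1$, and that reducedness cannot be dropped.

The theorem has an algorithmic consequence.
Here a Heegaard diagram is given as a subgraph of a cell decomposition of $\Sigma $, and the genus is part of the input.
\begin{corollary}\label{algorithm}
There is a polynomial-time algorithm that, given a Heegaard diagram, either produces a Heegaard diagram of the same splitting satisfying the rectangle condition, or correctly reports that the Hempel distance is at most ten.
\end{corollary}
\begin{proof}
We remove bigons at the start and after each move.
If some complementary region of the current diagram is not a disk, then some curve misses both systems, and we report $d(\Sigma )\leq 2$.
Otherwise the diagram is encoded by a ribbon graph whose vertices are the crossings.

Cut $\Sigma $ along $\alpha $, and regard the arcs of $\beta $ as the edges of a graph whose vertices are the $2g$ boundary circles.
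A curve disjoint from $\alpha $ can replace a component $e$ of $\alpha $ exactly when it separates the two copies of $e$.
By Lemma~\ref{lem_cut} below, the least intersection number of such a curve with $\beta $ is the size of a minimum cut between these two vertices, and the cut gives the curve explicitly.
So we can find a move that lowers the number of crossings, if there is one, in polynomial time, as in \cite{Roig-Ventura-Weil}.
The same applies to $\beta $.
The number of moves made is at most the initial number of crossings.
We end with a reduced diagram, and test the rectangle condition by listing its rectangles.
If the test fails, then $d(\Sigma )\leq 10$ by Theorem~\ref{converse}.
\end{proof}

\subsection{Estimates of the distance}

Masur--Schleimer \cite[Section~21]{Masur-Schleimer} gave an algorithm that computes the Hempel distance up to an error depending on the genus.
It uses train tracks to approximate closest point projections to the sets of meridians.
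Curve graphs were later shown to be hyperbolic with a constant independent of the genus \cite{Aougab,Bowditch,Clay-Rafi-Schleimer,Hensel-Przytycki-Webb}, and the sets of meridians to be uniformly quasiconvex; see \cite{Vokes}.

We show that a reduced diagram already displays the distance, with a uniform error.
\begin{theorem}\label{estimate}
There is a universal constant $K_0$ with the following property.
If $(\alpha ,\beta )$ is a reduced Heegaard diagram of a splitting $(\Sigma ,H,H^\ast )$ of any genus, then
\[
d(\Sigma )\leq d(e,e^\ast )\leq d(\Sigma )+K_0
\]
for all components $e$ of $\alpha $ and $e^\ast $ of $\beta $.
\end{theorem}
\noindent
The proof is in Subsection~\ref{proof_estimate}.
Distances between two given curves are computable \cite{Shackleton}, so the reduction above computes $d(\Sigma )$ up to a universal error.

\section{Definitions}\label{definitions}

In this section, we define reduced diagrams and recall the rectangle condition.

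Fix a hyperbolic metric on $\Sigma $, and realize all disk systems by geodesics.
If $\alpha $ and $\beta $ share a curve, then Theorem~\ref{converse} is vacuous and Theorem~\ref{estimate} is trivial, so we assume that they do not.
The points of $\alpha \cap \beta $ are the {\it crossings}.
We write $i(\cdot ,\cdot )$ for the geometric intersection number, summed over components.

A {\it piece} of $\alpha $ is a component $Y$ of the compact surface obtained by cutting $\Sigma $ along $\alpha $.
It is planar and has at least three boundary circles, which we call its {\it sides}.
Every curve in $Y$ is a meridian of $H$.
A simple, closed curve in $Y$ that separates two sides is essential in $\Sigma $.
The curves of $\beta $ meet $Y$ in geodesic arcs, called {\it $\beta $-arcs}, and possibly in closed curves.
The same terms are used with $\alpha $ and $\beta $ exchanged.

\subsection{Reduced diagrams}

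A minimal disk system has a single piece, with $2g$ sides.
Let $e$ be a component of the system, and let $f$ be a curve in the piece that separates the two sides coming from $e$.
The disk bounded by $f$ splits the complementary ball into two balls, and regluing them along the disk of $e$ gives a ball.
So replacing $e$ by $f$ gives a minimal disk system.
This replacement is a {\it Whitehead move}.
\begin{definition}
A Heegaard diagram $(\alpha ,\beta )$ is {\it reduced} if $i(f,\beta )\geq i(e,\beta )$ for every Whitehead move replacing a component $e$ of $\alpha $ by $f$, and the same holds with $\alpha $ and $\beta $ exchanged.
\end{definition}

\subsection{The rectangle condition}

Let $(\alpha ,\beta )$ be any diagram.
A {\it rectangle} is a quadrilateral component of the surface obtained by cutting $\Sigma $ along $\alpha \cup \beta $.
It lies in a piece $Y$ of $\alpha $ and in a piece $Y^\ast $ of $\beta $.
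Its {\it type} is $(uv,u^\ast v^\ast )$ if its edges in $\alpha $ lie on the sides $u,v$ of $Y$, and its edges in $\beta $ lie on the sides $u^\ast ,v^\ast $ of $Y^\ast $.
Here $uv$ and $u^\ast v^\ast $ are unordered pairs.

A finite graph is {\it $2$-connected} if it has at least three vertices and deleting any one vertex leaves a connected graph.
For distinct sides $u,v$ of $Y$, let $G(uv;Y^\ast )$ be the graph on the sides of $Y^\ast $ in which $u^\ast v^\ast $ is an edge when a rectangle of type $(uv,u^\ast v^\ast )$ exists.
Let $G(Y)$ be the graph on the sides of $Y$ in which $uv$ is an edge when $G(uv;Y^\ast )$ is $2$-connected for all pieces $Y^\ast $ of $\beta $.
\begin{definition}[\cite{Koda-Takao}]
The diagram satisfies the {\it rectangle condition} if $G(Y)$ is $2$-connected for all pieces $Y$ of $\alpha $.
\end{definition}
The pieces of a maximal system are pairs of pants, and a $2$-connected graph on three vertices is a triangle.
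So for maximal systems the definition asks for nine types of rectangles for each pair $(Y,Y^\ast )$, which is the condition of Casson--Gordon.

We will prove the following stronger property.
\begin{definition}
A diagram is {\it uniform} if one can choose a $2$-connected graph $\Gamma (Y)$ on the sides of each piece $Y$ of $\alpha $, and a $2$-connected graph $\Gamma (Y^\ast )$ on the sides of each piece $Y^\ast $ of $\beta $, such that a rectangle of type $(uv,u^\ast v^\ast )$ exists whenever $uv$ is an edge of some $\Gamma (Y)$ and $u^\ast v^\ast $ is an edge of some $\Gamma (Y^\ast )$.
\end{definition}
In a uniform diagram, $G(uv;Y^\ast )$ contains $\Gamma (Y^\ast )$ for every edge $uv$ of $\Gamma (Y)$.
Hence $G(Y)$ contains $\Gamma (Y)$, and the rectangle condition holds.

\section{Examples}\label{examples}

In this section, we show that both hypotheses of Theorem~\ref{converse} are needed.

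First, strong irreducibility alone is not enough.
The example of Kwon--Kang--Lee \cite{Kwon-Kang-Lee} is a strongly irreducible splitting of the double branched cover of the knot $8_5$, and it fails the condition of Casson--Gordon.
Thus the least integer that can replace $10$ in Theorem~\ref{converse} lies between $2$ and $10$.
Splittings of distance greater than ten exist in every genus \cite{Hempel}.

Second, every splitting with $d(\Sigma )\geq 3$ has a Heegaard diagram that fails the rectangle condition.
Start with any Heegaard diagram $(\alpha ,\beta )$, with $N$ crossings, and let $Y$ be the piece of $\alpha $.
There are infinitely many Whitehead moves replacing a given component of $\alpha $.
Since $\alpha \cup \beta $ fills $\Sigma $, one of them uses a geodesic $f$ with $i(f,\beta )>N$.
There are only $N$ $\beta $-arcs in $Y$, so one of them crosses $f$ at least twice.
As $f$ separates $Y$, the piece $Y'$ of the new system contains a $\beta $-arc from a side $v$ to itself.
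This arc divides the other sides into two non-empty sets that no $\beta $-arc joins.
So deleting $v$ disconnects $G(Y')$.

\section{Proofs}

In this section, we prove Theorems~\ref{converse} and~\ref{estimate}.
Put $r=2g-1$.

We use the following construction repeatedly.
Let $\lambda $ be a union of disjoint, simple, closed geodesics, and let $I$ be an embedded arc, possibly a point, that meets $\lambda $ transversely in $k\geq 1$ points.
These points cut the components of $\lambda $ that meet $I$ into $k$ arcs, which we call the {\it returns} of $\lambda $ to $I$.
A return $\delta $, together with the subarc of $I$ between its ends, forms a simple, closed curve $\widehat{\delta }$.
If $\delta $ has only one endpoint, then $\widehat{\delta }$ is a component of $\lambda $.
The arc $I$ will always be geodesic, or lie in a curve in minimal position with $\lambda $.
There are then no bigons, so $\widehat{\delta }$ is essential.

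The first lemma is a form of a known estimate; compare \cite{Aougab} and \cite[Section~2]{Bowditch}.
The growth of its base with the genus is what makes our constants universal.
\begin{lemma}\label{lem_distance}
If curves $x$ and $y$ satisfy $i(x,y)<r^j$ for a positive integer $j$, then $d(x,y)\leq 2j$.
\end{lemma}
\begin{proof}
Take $x$ and $y$ to be geodesics, and put $n=i(x,y)$.
If they fill $\Sigma $, with $F$ complementary disks, then $F-n=2-2g$, and so $n\geq r$.
Hence $n<r$ implies $d(x,y)\leq 2$.

Suppose that $r\leq n<r^j$.
Choose an arc $I$ in $y$ that contains exactly $r$ points of $x$.
One of the $r$ returns of $x$ to $I$, say $\delta $, has at most $n/r-1$ points of $y$ in its interior.
Pushing $\widehat{\delta }$ off $y$ along $I$ creates at most one more intersection, so $i(\widehat{\delta },y)\leq n/r<r^{j-1}$.
The subarc of $I$ in $\widehat{\delta }$ has at most $r-2$ points of $x$ in its interior, so in the same way $i(\widehat{\delta },x)\leq r-1$.
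The lemma follows by induction on $j$.
\end{proof}

Let $(\alpha ,\beta )$ be a Heegaard diagram, and let $Y$ and $Y^\ast $ be the pieces of $\alpha $ and $\beta $.
For disjoint sets $C,C'$ of sides of $Y$, let $w(C,C')$ be the number of $\beta $-arcs joining $C$ to $C'$.
We write $C^c$ for the set of sides not in $C$.
\begin{lemma}\label{lem_cut}
Given sides $s\in C$ and $s'\in C^c$, there is a curve in $Y$ that separates $s$ from $s'$ and meets $\beta $ in at most $w(C,C^c)$ points.
\end{lemma}
\begin{proof}
Take a regular neighborhood in $Y$ of the union of the sides in $C$ and the $\beta $-arcs with both ends on $C$.
Its frontier is a union of circles that separates $C$ from $C^c$ and meets $\beta $ in exactly $w(C,C^c)$ points.
Since $Y$ is planar, one of these circles separates $s$ from $s'$.
\end{proof}

From now on, suppose that $(\alpha ,\beta )$ is reduced, and let $N$ be its number of crossings.
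Let $m$ be the least value of $i(c,\beta )$ among curves $c$ in $Y$, including those parallel to a side.
Choose a curve $a$ in the interior of $Y$ that meets $\beta $ in exactly $m$ points.
We take it to be a geodesic or a nearby parallel copy of a side.
Likewise, let $m^\ast $ be the least value of $i(c,\alpha )$ among curves $c$ in $Y^\ast $, realized by a curve $b$ in the interior of $Y^\ast $.
Note that $a$ and $b$ are meridians of $H$ and $H^\ast $, so $d(a,b)\geq d(\Sigma )$.
Note also that $m,m^\ast \leq N$, and that $m,m^\ast \geq 1$ if $d(\Sigma )\geq 2$.

The next lemma is a quantitative version of Whitehead's cut vertex argument \cite{Whitehead}.
\begin{lemma}\label{lem_wave}
Let $v$ be a side of $Y$, and divide the other sides into non-empty sets $C_1$ and $C_2$.
Then $w(C_1,C_2)\geq m/2$.
\end{lemma}
\begin{proof}
Let $e$ be the component of $\alpha $ that gives the side $v$.
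We may assume that the other side given by $e$ is in $C_1$.
By Lemma~\ref{lem_cut}, some Whitehead move replaces $e$ by a curve that meets $\beta $ in at most $w(C_1,C_1^c)$ points.
Since the diagram is reduced,
\[
w(C_1,C_2)+w(C_1,v)\geq i(e,\beta )\geq w(C_1,v)+w(C_2,v).
\]
Thus $w(C_1,C_2)\geq w(C_2,v)$.
Lemma~\ref{lem_cut} applied to $C_2$ now gives
\[
m\leq w(C_1,C_2)+w(C_2,v)\leq 2w(C_1,C_2).\qedhere
\]
\end{proof}

\subsection{Necessity of the rectangle condition}\label{proof_converse}

We prove Theorem~\ref{converse}, and assume that $d(\Sigma )>10$ throughout this subsection.

First, we choose the graphs $\Gamma (Y)$ and $\Gamma (Y^\ast )$.
Two $\beta $-arcs are {\it parallel} if they bound a quadrilateral in $Y$ together with two arcs of $\partial Y$.
A parallel class of $\beta $-arcs joining two distinct sides, together with the quadrilaterals between them, is a {\it band} of $Y$.
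Its {\it width} is the number of arcs in the class.
A band of width $k\geq 2$ is a quadrilateral made up of $k-1$ rectangles of the diagram.
Put
\[
K=8g-10,
\]
and call a band of $Y$ {\it wide} if its width is at least $m/K$.
Let $\Gamma (Y)$ be the graph on the sides of $Y$ in which two sides are adjacent when a wide band joins them.
Define the wide bands of $Y^\ast $ and the graph $\Gamma (Y^\ast )$ in the same way, using $\alpha $-arcs and $m^\ast $.
\begin{lemma}\label{lem_connected}
The graphs $\Gamma (Y)$ and $\Gamma (Y^\ast )$ are $2$-connected.
\end{lemma}
\begin{proof}
By symmetry, we treat only $\Gamma (Y)$.
Let $v$, $C_1$, $C_2$ be as in Lemma~\ref{lem_wave}.
We must find a wide band joining $C_1$ to $C_2$.
At least $m/2$ arcs join these sets, so it suffices to show that they lie in at most $K/2=4g-5$ bands.

Take one arc from each of these bands, and collapse each side of $Y$ to a point.
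We obtain a bipartite graph in the sphere, with the $2g-1$ vertices $C_1\cup C_2$ and at least one edge.
The point $v$ lies in one of its faces.
If the graph is disconnected, then some face touches two components, one of which has an edge and so has vertices of both colors on that face.
We can then join these components by an edge, keeping the graph bipartite.
Repeat this until the graph is connected.

All faces are now disks with an even number of edges.
A face with two edges is bounded by two of the original arcs, because the added edges lie on no cycle.
These arcs are not parallel, so the face contains $v$.
If there are $E$ edges and $F$ faces, we get $2E\geq 4F-2$.
Since $F=E-(2g-1)+2$, it follows that $E\leq 4g-5$.
\end{proof}

Second, we show that $m$ and $m^\ast $ are large compared with the number of crossings.
\begin{lemma}\label{lem_product}
We have $mm^\ast \geq r^5N$.
\end{lemma}
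\begin{proof}
Put $h=\lfloor m/r\rfloor +1$.
Then $h\leq m$, and each component of $\alpha $ contains at least $m$ crossings.
Orient $\alpha $.
For each crossing $p$, let $I_p$ be the shortest arc of $\alpha $ that starts at $p$ and contains $h$ crossings.
Each of the $m^\ast $ points of $b\cap \alpha $ lies in exactly $h-1$ of these $N$ arcs.
So one of the arcs, say $I$, contains at most
\[
\frac{(h-1)m^\ast }{N}\leq \frac{mm^\ast }{rN}
\]
points of $b$.
One of the $h$ returns of $\beta $ to $I$, say $\delta $, contains at most $m/h<r$ points of $a$.
Since $a$ misses $\alpha $ and $b$ misses $\beta $, we have
\[
i(\widehat{\delta },a)<r\qquad \text{and}\qquad i(\widehat{\delta },b)\leq \frac{mm^\ast }{rN}.
\]
If $mm^\ast <r^5N$, then Lemma~\ref{lem_distance} gives $d(a,b)\leq 2+8$, contrary to $d(\Sigma )>10$.
\end{proof}
\noindent
In particular $m,m^\ast \geq r^5>K$, so every wide band has width at least two.

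Third, we find the rectangles.
\begin{lemma}\label{lem_overlap}
Any wide band $R$ of $Y$ and any wide band $R^\ast $ of $Y^\ast $ have a rectangle in common.
\end{lemma}
\begin{proof}
Both bands are unions of rectangles of the diagram, so it suffices to show that their interiors meet.
Assume that they do not.

Let $k\geq m/K$ be the width of $R$.
Choose a geodesic segment $\omega $ in $R$ that joins its two outermost $\beta $-arcs and misses $\partial Y$.
By taking it close to $\partial Y$, we arrange that it also misses $a$.
It meets $\beta $ in exactly $k$ points.
Choose $\omega ^\ast $ in $R^\ast $ in the same way, missing $\beta $ and $b$.
The ends of $\omega $ are on $\beta $, and those of $\omega ^\ast $ are on $\alpha $.
The interiors of the two segments lie in the interiors of $R$ and $R^\ast $.
Therefore $\omega $ and $\omega ^\ast $ are disjoint.

Call a return of $\beta $ to $\omega $ {\it short} if it contains fewer than $r^2$ points of $a$.
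Call a return of $\alpha $ to $\omega ^\ast $ {\it short} if it contains fewer than $r^2$ points of $b$.
\begin{claim}
There are at least $m/(2r^2)$ short returns to $\omega $, and at least $m^\ast /(2r^2)$ short returns to $\omega ^\ast $.
\end{claim}
\begin{proof}
The $k$ returns to $\omega $ contain at most $m$ points of $a$ in total, so at most $m/r^2$ of them are not short.
Since $2r^2-3K=8(g-2)^2\geq 0$, we have
\[
k-\frac{m}{r^2}\geq \frac{m}{K}-\frac{m}{r^2}\geq \frac{m}{2r^2}.
\]
The argument for $\omega ^\ast $ is the same.
\end{proof}
\noindent
By the claim and Lemma~\ref{lem_product}, the number of pairs $(\delta ,\delta ^\ast )$ of short returns to $\omega $ and $\omega ^\ast $ is at least
\[
\frac{mm^\ast }{4r^4}\geq \frac{rN}{4}>\frac{N}{2}.
\]
No crossing lies on $\omega $ or $\omega ^\ast $, so each of the $N$ crossings lies in $\delta \cap \delta ^\ast $ for at most one pair.
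Hence there is a pair with at most one point in $\delta \cap \delta ^\ast $.

For this pair, put $x=\widehat{\delta }\subset \omega \cup \beta $ and $y=\widehat{\delta ^\ast }\subset \omega ^\ast \cup \alpha $.
The intersections $\omega \cap \omega ^\ast $, $\omega \cap \alpha $ and $\beta \cap \omega ^\ast $ are empty, so $x\cap y=\delta \cap \delta ^\ast $.
Also $x\cap a=\delta \cap a$ and $y\cap b=\delta ^\ast \cap b$.
Thus
\[
i(a,x)<r^2,\qquad i(x,y)\leq 1<r,\qquad i(y,b)<r^2.
\]
Lemma~\ref{lem_distance} gives $d(a,b)\leq 4+2+4$, contrary to $d(\Sigma )>10$.
\end{proof}

If $R$ joins $u$ to $v$ and $R^\ast $ joins $u^\ast $ to $v^\ast $, then a common rectangle has type $(uv,u^\ast v^\ast )$.
By Lemmas~\ref{lem_connected} and~\ref{lem_overlap}, the diagram is uniform.
This proves the first assertion of Theorem~\ref{converse}.

It remains to enlarge the disk systems.
In the next lemma, $(\alpha ,\beta )$ is any diagram of the splitting.
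\begin{lemma}\label{lem_extension}
If $(\alpha ,\beta )$ is uniform and $\alpha $ is not maximal, then a meridian can be added to $\alpha $ so that the diagram remains uniform.
\end{lemma}
\begin{proof}
Let $Z$ be a piece of $\alpha $ with at least four sides, and put $\Gamma =\Gamma (Z)$.
Every edge of $\Gamma $ occurs in the type of a rectangle, so its two sides are joined by a $\beta $-arc.
\begin{claim}
There is an edge $uv$ of $\Gamma $ such that $\Gamma -u-v$ is connected.
\end{claim}
\begin{proof}
Fix $u$.
Choose a neighbor $v$ of $u$ and a component $C$ of $\Gamma -u-v$ so that $C$ is as large as possible.
Assume that there is another component $C'$.
Since $\Gamma -v$ is connected, $u$ has a neighbor $v'$ in $C'$.
Since $\Gamma -u$ is connected, $v$ has a neighbor in $C$.
Then $C\cup \{ v\} $ lies in one component of $\Gamma -u-v'$, contrary to the choice of $C$.
\end{proof}
\noindent
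Let $\varepsilon $ be a $\beta $-arc from $u$ to $v$.
Any other $\beta $-arc from $u$ to $v$ cuts $Z$, together with $\varepsilon $, into two regions.
The edges of the connected graph $\Gamma -u-v$ are realized by $\beta $-arcs, so all remaining sides lie in one of these regions.
The other region is a quadrilateral.
Hence all $\beta $-arcs from $u$ to $v$ are parallel to $\varepsilon $.

Let $z_0$ be the frontier of a thin regular neighborhood of $u\cup \varepsilon \cup v$ in $Z$.
It is not parallel to a side, so it is isotopic to a geodesic $z$ in the interior of $Z$.
We add this meridian to $\alpha $.
It cuts $Z$ into a pair of pants $Z'$ with sides $u,v,z'$, and a piece $Z''$ whose sides are $z''$ and the remaining sides of $Z$.
Let $\Gamma (Z')$ be the triangle.
Let $\Gamma (Z'')$ be obtained from $\Gamma $ by contracting the edge $uv$ to the vertex $z''$ and merging multiple edges.
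It is $2$-connected: deleting $z''$ leaves $\Gamma -u-v$, and deleting another vertex leaves a contraction of a connected graph.
We keep the graphs of all other pieces.

Geodesics form no bigons with each other or with $\partial Z$.
So $z$ misses every $\beta $-arc that is properly isotopic in $Z$ to an arc missing $z_0$.
In particular, it misses the $\beta $-arcs from $u$ to $v$, and those with no end on $u\cup v$.
Moreover, $z$ meets any rectangle in arcs running from one edge in $\beta $ to the other.

Fix an edge $u^\ast v^\ast $ of the graph of a piece of $\beta $, and consider a rectangle of type $(st,u^\ast v^\ast )$, where $st$ is an edge of $\Gamma $.
If $st=uv$, or if neither $s$ nor $t$ is in $\{ u,v\} $, then $z$ misses the rectangle, which survives.
If $s\in \{ u,v\} $ and $t\notin \{ u,v\} $, then $z$ cuts it into smaller rectangles.
The first and last of them have types $(sz',u^\ast v^\ast )$ and $(z''t,u^\ast v^\ast )$.
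Since $\Gamma $ is $2$-connected, each of $u$ and $v$ has a neighbor outside $\{ u,v\} $.
So we obtain the required rectangles for all edges of $\Gamma (Z')$ and $\Gamma (Z'')$.
Rectangles outside $Z$ are unchanged.
\end{proof}

Uniformity is symmetric in $\alpha $ and $\beta $.
Applying Lemma~\ref{lem_extension} $2g-3$ times on each side, we obtain a uniform diagram of maximal disk systems.
This completes the proof of Theorem~\ref{converse}.

\subsection{Estimates of the distance}\label{proof_estimate}

We prove Theorem~\ref{estimate}.
We return to a reduced Heegaard diagram $(\alpha ,\beta )$ with the notation $Y,m,m^\ast ,a,b$, and make no assumption on $d(\Sigma )$.
The lower bound in the theorem holds by definition.
If $m=0$ or $m^\ast =0$, then $a$ or $b$ misses both systems, and $d(e,e^\ast )\leq 2$.
So we assume that $m,m^\ast \geq 1$.

Following Przytycki--Sisto \cite{Przytycki-Sisto}, a {\it bicorn} between curves $x$ and $y$ in minimal position is $x$, or $y$, or a simple, closed curve made of one arc of each.
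We write
\[
(x\cdot y)_z=\tfrac{1}{2}\bigl( d(x,z)+d(y,z)-d(x,y)\bigr)
\]
for the Gromov product.
We use the existence of a constant $D$, independent of $g$, with the following properties:
\begin{itemize}
\item[(1)] $(x\cdot y)_z\geq \min \{ (x\cdot t)_z,(t\cdot y)_z\} -D$ for all curves $x,y,z,t$;
\item[(2)] $(x\cdot y)_z\leq D$ whenever $z$ is a bicorn between $x$ and $y$.
\end{itemize}
Property (1) is uniform hyperbolicity \cite{Aougab,Bowditch,Clay-Rafi-Schleimer,Hensel-Przytycki-Webb}.
For (2), it is shown in \cite[Section~2]{Przytycki-Sisto} that the bicorns between two curves span a connected subgraph, and that these subgraphs form $1$-slim triangles, in a graph on the same vertices whose metric is within a factor two of $d$.
By \cite[Proposition~3.1]{Bowditch}, they lie uniformly close to geodesics of that graph, and hence to geodesics of the curve graph.
See also \cite{Vokes}.

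\begin{lemma}\label{lem_bicorn}
For every meridian $c$ of $H$, there is a bicorn $x$ between $c$ and a component of $\beta $ such that $d(x,a)\leq 2$.
\end{lemma}
\begin{proof}
If $i(c,\alpha )=0$, take $x=c$.
Otherwise, perturb the geodesic representative of $c$ so that it is in minimal position with $\alpha $, $\beta $ and $a$, with no triple points.
A disk bounded by $c$ can be made to meet the disks bounded by $\alpha $ in arcs only.
An outermost arc gives a subarc $J$ of $c$ that lies in $Y$ and joins a side $v$ to itself.
As there are no bigons, $J$ divides the other sides into two non-empty sets.
By Lemma~\ref{lem_wave}, it meets $\beta $ in at least $m/2$ points.

If $J$ misses $a$, put $I=J$.
If not, then since $a$ separates $Y$, there is a subarc $I$ of $J$ that meets $a$ exactly at its two ends.
With the two arcs of $a$ between these ends, $I$ forms two essential curves in $Y$.
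Each meets $\beta $ at least $m$ times, and together they meet it $m+2|I\cap \beta |$ times.
So in both cases the interior of $I$ misses $a$ and contains at least $m/2$ points of $\beta $.

One of the returns of $\beta $ to $I$, say $\delta $, therefore contains at most two points of $a$.
The bicorn $x=\widehat{\delta }$ satisfies $i(x,a)\leq 2<r$, and Lemma~\ref{lem_distance} applies.
\end{proof}

Now let $c$ and $c^\ast $ be meridians of $H$ and $H^\ast $ with $d(c,c^\ast )=d(\Sigma )$.
Let $x$ be the bicorn given by Lemma~\ref{lem_bicorn}, between $c$ and a component $f$ of $\beta $.
We have $d(x,a)\leq 2$ and $d(f,b)\leq 1$, so (2) gives $(c\cdot b)_a\leq D+3$.
Put $D'=D+3$.
By symmetry, $(c^\ast \cdot a)_b\leq D'$.
It follows that
\[
(c^\ast \cdot b)_a=d(a,b)-(c^\ast \cdot a)_b\geq d(a,b)-D'
\qquad \text{and}\qquad
d(a,c^\ast )\geq d(a,b)-2D'.
\]
By (1), one of $(c^\ast \cdot b)_a$ and $(c\cdot c^\ast )_a$ is at most $D'+D$.
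In the first case, $d(a,b)\leq 2D'+D$.
In the second case,
\[
d(c,c^\ast )\geq d(a,c^\ast )-2(D'+D)\geq d(a,b)-4D'-2D.
\]
So in either case $d(a,b)\leq d(\Sigma )+4D'+2D$.
Finally, $a$ misses $\alpha $ and $b$ misses $\beta $, so $d(e,e^\ast )\leq d(a,b)+2$.
This proves Theorem~\ref{estimate} with $K_0=6D+14$.

\end{document}
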